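\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vu}{\vec u}
\newcommand{\vp}{\vec\varphi}
\newcommand{\vs}{\vec\psi}
\newcommand{\ri}{\rho_\infty}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fr}{\mathfrak r}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Asymptotic stability of solitary waves]{Asymptotic stability of solitary waves of a generalized two-component Camassa-Holm system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
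We prove that the smooth solitary waves of the generalized two-component Camassa-Holm system with $\sigma\le1$ are asymptotically stable in the energy space. The result covers all waves traveling in one direction for every shear $A\ge0$, and all waves traveling in either direction for $0\le A\le1$. There is no restriction on the amplitude, no exceptional set of speeds and no spectral hypothesis. Perturbations are only required to be small in $H^1\times L^2$, and the solution is followed beyond wave breaking. The same theorem holds for the smooth solitary waves of the hyperelastic rod equation. The proof does not use integrability. It rests on an identity that excludes embedded eigenvalues and on a local relative energy inequality for weak solutions.
\end{abstract}

\maketitle

\section{Introduction}

The solitary waves of the Korteweg-de Vries (KdV) equation attract nearby solutions. A slightly perturbed wave leaves the perturbation behind and settles down to a wave of slightly different speed. This property, called asymptotic stability, was proved by Pego and Weinstein \cite{PW} in weighted spaces and by Martel and Merle \cite{MM1,MM2} in the energy space. For the Benjamin-Bona-Mahony (BBM) equation it was established in \cite{MW,Mi,ED,Ma}, and Cuccagna, Del Santo and Maeda \cite{CDM} recently treated all stable waves of the BBM equations with power nonlinearities.

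Less is known for models in which waves can break, such as the Camassa-Holm (CH) equation \cite{CH}. Molinet \cite{Mo} proved the asymptotic stability of its peakons, and Chen, Lan, Liu and Wang \cite{CLLW} that of its smooth solitons. Both theorems assume that $u_0-u_{0,xx}$ is a nonnegative measure, which prevents breaking, and the linear theory of \cite{CLLW} comes from complete integrability.

We consider the generalized two-component CH system of Chen and Liu \cite{CL},
\begin{equation}\label{sys}
\left\{\begin{array}{l}
u_t-u_{txx}-Au_x+3uu_x-\sigma(2u_xu_{xx}+uu_{xxx})+\rho\rho_x=0,\\
\rho_t+(\rho u)_x=0,
\end{array}\right.
\end{equation}
which describes shallow water waves on a linear shear flow of strength $A$. Here $u\to0$ and $\rho\to1$ as $|x|\to\infty$. A Lax pair is available for $\sigma=1$ \cite{CI}. For other values of $\sigma$ the system has two different characteristic speeds, $\sigma u$ and $u$. The reduction $\rho\equiv0$ contains the hyperelastic rod equation of Dai \cite{Dai} ($A=0$), the BBM equation ($\sigma=0$) and the CH equation ($\sigma=1$).

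Chen, Liu and Qiao \cite{CLQ} classified the solitary waves of \eqref{sys}. Let $A_1>0>A_2$ be the roots of $y^2+Ay-1=0$. For $\sigma\le1$ there is one smooth wave $\vp_c$ for each speed $c>A_1$ or $c<A_2$, and it is shown in \cite{CLQ} that these waves are orbitally stable for as long as the perturbed solution exists. The case $\sigma=1$ is due to Zhang and Liu \cite{ZL}, and the rod equation to Constantin and Strauss \cite{CS}. These results do not say what the solution does for large times, or after it has broken.

We answer both questions. Let $\sigma\le1$ and $A\ge0$, and suppose that either $c<A_2$, or $c>A_1$ and $A\le1$. We show that a solution starting near $\vp_c$ in $H^1\times L^2$ converges, up to translation, to a nearby solitary wave. The convergence is strong in the energy norm on a half-line whose endpoint moves only slightly faster than the long linear waves. The precise statement is Theorem \ref{thm_main}. In particular, without shear every smooth solitary wave with $\sigma\le1$ is asymptotically stable. The theorem also covers all smooth solitary waves of the rod equation with $\sigma<1$. It holds in a class of weak solutions, with defect measures, which contains the global classical solutions and in which every finite energy datum has a global solution. We do not treat $\sigma>1$, nor the waves with $c>A_1$ when $A>1$ (see Remark \ref{rk_range}).

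The main difficulty is to exclude eigenvalues embedded in the continuous spectrum of the linearized operator. For two-way models this has been done, for instance, for small waves of the Benney-Luke equation \cite{MPQ} and for the good Boussinesq equation \cite{BCDM}. Here it is a fourth order problem with three parameters, and the profile is not explicit. We start from the dual variables and the weight $-\varphi'/\varphi$ of Martel \cite{Ma}. For \eqref{sys} the resulting identity is indefinite. We combine it with identities that are quadratic in the frequency and that use the vanishing of a conserved flux, and we obtain an integrand which is pointwise nonnegative at every amplitude.

In the nonlinear argument we pair two virial estimates with a resolvent estimate in the weighted spaces of \cite{PW}. This follows the general plan of \cite{CDM,BCDM}; see also \cite{KMM}. Our system is quasilinear, and we have neither uniqueness nor continuous dependence in the energy space. We therefore derive the virial estimates from a relative energy inequality, of the kind used for weak-strong uniqueness in \cite{BDS}.

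Section \ref{sec_waves} introduces the solutions and the solitary waves. The linearized operator is studied in Section \ref{sec_lin}, and asymptotic stability is proved in Section \ref{sec_stab}. In Section \ref{sec_global} we construct global solutions.

\section{Solitary waves}\label{sec_waves}

Write $\rho=\ri+\eta$. We treat together the \emph{system}, where $\ri=1$, and the \emph{scalar case}, where $\ri=0$ and $\eta\equiv0$. In the scalar case all second components and all second equations below are to be deleted. Let
\[
X=H^1(\R)\times L^2(\R),\qquad Y=L^2(\R)\times H^{-1}(\R),\qquad I=\operatorname{diag}(1-\partial_x^2,1).
\]
The inner product of $X$ is $(\cdot,\cdot)$, and $p(x)=\frac12e^{-|x|}$. For $\vu=(u,\eta)$ the conserved functionals of \eqref{sys} are
\[
E(\vu)=\frac12\int(u^2+u_x^2+\eta^2),\qquad
F(\vu)=\frac12\int(u^3+\sigma uu_x^2+2\ri u\eta+u\eta^2-Au^2).
\]
To allow for concentration in $u_x^2$ and $\eta^2$, we add to them nonnegative measures $\nu_1$ and $\nu_2$, and set
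\begin{gather*}
\mathcal E=\tfrac12(u^2+u_x^2+\eta^2+\nu_1+\nu_2),\qquad
\mathcal D=\tfrac12(\sigma u_x^2+\eta^2+\sigma\nu_1+\nu_2),\\
\Pi=p*\big(\ri\eta-Au+\tfrac{3-\sigma}2u^2+\mathcal D\big),\qquad
\mathcal J=u\mathcal D+u\Pi+\tfrac A2u^2+\tfrac{\sigma-1}2u^3 .
\end{gather*}
With $\nu_1=\nu_2=0$, system \eqref{sys} reads
\begin{equation}\label{weak}
u_t+\big(\tfrac\sigma2u^2+\Pi\big)_x=0,\qquad \eta_t+\big((\ri+\eta)u\big)_x=0,
\end{equation}
and its classical solutions satisfy $\mathcal E_t+\mathcal J_x=0$.

\begin{definition}\label{def_sol}
A bounded, weakly continuous map $\vu:[0,\infty)\to X$ with $\vu(0)=\vu_0$ is an admissible solution if there are weakly measurable families $\nu_1(t),\nu_2(t)$ of nonnegative measures of bounded mass such that:
\begin{enumerate}
\item[(i)] \eqref{weak} holds in the sense of distributions;
\item[(ii)] $\mathcal E_t+\mathcal J_x\le0$ in the sense of distributions on $[0,\infty)\times\R$, with initial value $\frac12(u_0^2+u_{0,x}^2+\eta_0^2)$;
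\item[(iii)] for every $t$, with $\ell(t)=E(\vu_0)-E(\vu(t))$, one has $F(\vu_0)-F(\vu(t))=V(t)\ell(t)$ for some number $V(t)$ in the closed convex hull of the values of $\sigma u$ and $u$ on $[0,t]\times\R$ (of $\sigma u$ alone in the scalar case).
\end{enumerate}
\end{definition}

Global classical solutions are admissible, with $\nu_1=\nu_2=0$. Condition (iii) holds trivially whenever $E$ and $F$ are conserved, but it also allows energy to be dissipated. By (ii),
\begin{equation}\label{loss}
\ell(t)\ge0\ \text{ for all }t,\qquad (\nu_1+\nu_2)(t)(\R)\le2\ell(t)\ \text{ for a.e. }t.
\end{equation}

The map $(u,\eta)(t,x)\mapsto(-u,\eta)(t,-x)$ preserves admissibility and changes $A$ to $-A$. It sends the waves with $c<A_2$ to waves with $c>A_1$. We therefore allow $A$ to have either sign and consider only positive speeds. Put $A_1=\frac12\big(-A+\sqrt{A^2+4\ri^2}\big)$. Until the end of Section \ref{sec_stab} we assume
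\begin{equation}\label{hyp}
\sigma\le1,\qquad c>A_1,\qquad
\begin{cases}A\le1&\text{for the system},\\ A\le0,\ (\sigma,A)\ne(1,0)&\text{in the scalar case}.\end{cases}
\end{equation}
The excluded pair corresponds to the CH peakon.

By \cite[Section 2]{CLQ}, or by direct integration, the smooth solitary wave $\vp_c=(\varphi,\zeta)$ satisfies
\begin{equation}\label{profile}
a\varphi'^2=h\varphi^2,\qquad \zeta=n\varphi,\qquad \ri+\zeta=cn,
\end{equation}
where
\[
a=c-\sigma\varphi,\qquad b=c-\varphi,\qquad n=\ri/b,\qquad h=b+A-\ri n,
\]
and $n\equiv0$ in the scalar case. We also write $k=1+n^2$. The profile $\varphi$ is even, positive and decreasing for $x>0$, with $\varphi(0)=c-A_1$. Thus $\inf a>0$, and $b\ge A_1>0$ for the system. The profile is a homoclinic orbit of a hyperbolic equilibrium, so it is smooth in $(c,x)$. Locally uniformly in $c$, there is $\kappa\in(0,1)$ such that $\vp_c$ and each of its derivatives are $O(e^{-\kappa|x|})$.

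The wave is a critical point of $cE-F$, with Hessian
\[
\cH_c=\begin{pmatrix}L&-cn\\-cn&b\end{pmatrix},\qquad
L=-\partial_x\,a\,\partial_x+c+A-3\varphi+\sigma\varphi''.
\]
The linearized flow in the moving frame is generated by $\cG_c=I^{-1}\partial_x\cH_c:X\to Y$. For $\vs=(\psi,\theta)$,
\begin{equation}\label{gen}
\begin{gathered}
\cG_c\vs=\partial_x\big(a\psi-p*g_1,\ b\theta-cn\psi\big),\\
g_1=\big((3-\sigma)\varphi-A\big)\psi+\sigma\varphi_x\psi_x+(\ri+\zeta)\theta .
\end{gathered}
\end{equation}
Differentiating the profile equation gives $\cH_c\vp_c'=0$ and $\cH_c\partial_c\vp_c=-I\vp_c$. Hence
\begin{equation}\label{kernel}
\cG_c\vp_c'=0,\qquad \cG_c\partial_c\vp_c=-\vp_c',\qquad (\cG_c\vs,\vp_c)=0 .
\end{equation}

The next lemma is proved for the system in \cite[Section 3]{CLQ}. We recall the argument in order to cover all of \eqref{hyp}.

\begin{lemma}\label{lm_coer}
We have $(\partial_c\vp_c,\vp_c)=\frac d{dc}E(\vp_c)>0$. If $(\vs,\vp_c)=(\vs,\vp_c')=0$, then $\langle\cH_c\vs,\vs\rangle\gtrsim\|\vs\|_X^2$, locally uniformly in $c$.
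\end{lemma}

\begin{proof}
With $b$ as the variable of integration,
\[
E(\vp_c)=\int_{A_1}^c(c-b)\big(k\sqrt{a/h}+\sqrt{h/a}\,\big)\,db .
\]
Here $h$ and $k$ depend only on $b$, and $a=(1-\sigma)c+\sigma b$. We have $\partial_c[(c-b)\sqrt a]>0$ and $\partial_c[(c-b)/\sqrt a]=(a+b)/(2a^{3/2})>0$. This proves the first claim.

Next, $\langle\cH_c\vs,\vs\rangle=\langle K\psi,\psi\rangle+\int b(\theta-cn\psi/b)^2$, where $K=L-c^2n^2/b$. The Sturm-Liouville operator $K$ has positive essential spectrum and annihilates $\varphi'$, which has one zero. So $\cH_c$ has one negative direction and kernel $\R\vp_c'$, and the rest of its spectrum is positive and bounded away from zero. By \cite[Theorem 3.3]{GSS}, these properties and $\frac d{dc}E(\vp_c)>0$ imply the stated coercivity. Uniformity follows by continuity in $c$.
\end{proof}

We also need the fact that the solitary waves outrun all linear waves. For complex numbers we write $z\cdot y=\operatorname{Re}(z\bar y)$. Let $\cG_\infty$ be the constant coefficient operator obtained from \eqref{gen} by setting $\varphi=\zeta=0$.

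\begin{lemma}\label{lm_free}
\emph{(1)} Let $v>A_1$, $\xi\in\R$ and $\Lambda=1+\xi^2$. Uniformly in $\xi$,
\[
q_v(\xi;z,y):=\Big(v\Lambda+\frac{2A}\Lambda-A\Big)|z|^2-\frac{2\ri}\Lambda z\cdot y+v|y|^2\gtrsim\Lambda|z|^2+|y|^2 .
\]
\emph{(2)} If $\gamma>0$ is small, then for all $\omega\in\R$ and $0<|\operatorname{Re}\alpha|\le\gamma$ the equation $\cG_\infty\vs=i\omega\vs$ has no nonzero solution $\vs=(z,y)e^{\alpha x}$.
\end{lemma}

\begin{proof}
(1) In the scalar case the coefficient of $|z|^2$ is at least $(v+A)\Lambda$. For the system the determinant is $D(\Lambda)=v^2\Lambda+vA(2/\Lambda-1)-\Lambda^{-2}$. We have $D(1)>0$ and $D(\Lambda)/\Lambda\to v^2$. Since $A\le1$, also $D'(\Lambda)\ge(v-\Lambda^{-2})^2$. So $D(\Lambda)\gtrsim\Lambda$, which gives (1).

(2) The equations are $(i\omega-c\alpha)z=-\alpha\pi_0$ and $(i\omega-c\alpha)y=-\ri\alpha z$, where $\pi_0=(\ri y-Az)/(1-\alpha^2)$. Multiply them by $(1+|\alpha|^2)\bar z$ and $\bar y$, add the real parts and divide by $\operatorname{Re}\alpha$. This gives
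\[
c(1+|\alpha|^2)|z|^2+c|y|^2-2\pi_0\cdot z-A|z|^2=0 .
\]
The left side is $q_c(\operatorname{Im}\alpha;z,y)+O(\gamma)(|z|^2+|y|^2)$, so $z=y=0$.
\end{proof}

\section{The linearized operator}\label{sec_lin}

Fix $c$ and drop it from the notation. Let $\gamma\in(0,\kappa/10]$ be as in Lemma \ref{lm_free}(2). Let $X_\gamma$ and $Y_\gamma$ be the complex spaces with norms $\|e^{\gamma x}\vs\|_X$ and $\|e^{\gamma x}\vs\|_Y$. The key result of the paper is the following.

\begin{theorem}\label{thm_spec}
Assume \eqref{hyp}. If $\omega\in\R\setminus\{0\}$, $\vs\in X_\gamma$ and $\cG\vs=i\omega\vs$, then $\vs=0$.
\end{theorem}

Let $\vs$ be such a solution and put $(z,y)=(i\omega)^{-1}I^{-1}\cH\vs\in X_\gamma$. Then $(z',y')=\vs$ and
\begin{equation}\label{dual}
i\omega(z-z'')=Lz'-cny',\qquad i\omega y=by'-cnz' .
\end{equation}
This is a linear system $\mathbf z'=M(x)\mathbf z$ for $\mathbf z=(z,z',z'',y)$, with $M(x)=M_\infty+O(e^{-\kappa|x|})$. Hence $\mathbf z$ is smooth and $|\mathbf z|\lesssim e^{-\gamma x}$.

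\begin{lemma}\label{lm_decay}
The functions $z,y$ and their derivatives are $O(e^{-\gamma|x|})$, and
\begin{equation}\label{flux}
\Phi(\mathbf z):=a\operatorname{Im}(z''\bar z')+\tfrac\omega2\big(|z|^2+|y|^2-|z'|^2\big)\equiv0 .
\end{equation}
\end{lemma}

\begin{proof}
Multiply the equations \eqref{dual} by $\bar z'$ and $\bar y'$ and add the imaginary parts. This shows that $\Phi(\mathbf z)$ is constant, and it vanishes at $+\infty$.

By Lemma \ref{lm_free}(2), $M_\infty$ has no eigenvalue with $0<|\operatorname{Re}\alpha|\le\gamma$. Variation of constants therefore gives $\mathbf z=\mathbf z_\infty+O(e^{\gamma x})$ as $x\to-\infty$, where $\mathbf z_\infty$ solves the limiting system and is a finite sum of terms $x^de^{i\xi x}\mathbf v$ with $\xi$ real. We must show that $\mathbf z_\infty=0$.

An eigenvector $\mathbf v=(z_0,i\xi z_0,-\xi^2z_0,y_0)$ of $M_\infty$ with eigenvalue $i\xi$ satisfies
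\[
\omega\Lambda z_0=\xi\big((c\Lambda+A)z_0-\ri y_0\big),\qquad \omega y_0=\xi(cy_0-\ri z_0).
\]
Multiplying by $\bar z_0,\bar y_0$ and using $c(c+A)>\ri^2$, we see that $\omega\xi>0$. The same two equations show that the limiting form of $\Phi$ takes the value $\Phi_\infty(\mathbf v)=\frac\xi2q_c(\xi;z_0,y_0)$. Thus $\omega\Phi_\infty(\mathbf v)>0$.

Suppose $\mathbf z_\infty\ne0$, and let $d$ be the highest power of $x$ in it. The nonzero coefficients $\mathbf v_j$ of the terms $x^de^{i\xi_jx}$ are eigenvectors. As $l\to\infty$, the mean of $\Phi(\mathbf z)$ over $[-l,0]$ is then $l^{2d}\big(\sum_j\Phi_\infty(\mathbf v_j)/(2d+1)+o(1)\big)$. This contradicts \eqref{flux}.
\end{proof}

We introduce the notation
\[
\mu=-\varphi'/\varphi,\quad s=\sigma\mu^2,\quad \tau=\varphi/c,\quad \beta=b/a,\quad H=h/b,\quad N=n^2 .
\]
In the scalar case with $A=0$ we have $b(0)=0$, and pointwise statements are meant for $x\neq0$. From \eqref{profile},
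\begin{equation}\label{rel}
\mu^2=\beta H,\qquad 2a\mu'=\varphi(k-s),\qquad \varphi''=\varphi(\mu^2-\mu'),\qquad b\zeta'=cn\varphi'=-c\mu\zeta .
\end{equation}
Our unknowns will be
\[
P=z'+\mu z,\qquad R=y-nz,\qquad T=i\omega z/c,\qquad S=i\omega y/c .
\]
In these variables \eqref{dual} becomes
\begin{align}
c(T-T'')&=-\varphi^{-1}(a\varphi P')'-(\varphi-\sigma\varphi'')P-cnR',\label{E1}\\
cS&=bR'-\zeta P.\label{E2}
\end{align}
The second equation is immediate. For the first, compare $Lz'-cn(nz)'$ with the two terms containing $P$. Both are third order operators in $z$ that annihilate $\varphi$. By \eqref{rel}, in both of them the coefficients of $z'''$, $z''$ and $z'$ are $-a$, $-a'$ and $c+A-3\varphi+\sigma\varphi''-cN$. So they agree.

\begin{lemma}\label{lm_id}
Let $w$ be a smooth real function, bounded together with its derivatives. Then
\begin{gather}
\int\Big[\frac{\varphi(3k-s)}4|P|^2-\zeta'P\cdot R+\frac{c\mu'}2|R|^2-c\mu'P\cdot T\Big]=0,\label{id1}\\
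\begin{split}
&\int w\varphi\Big[\frac{3|T|^2+|T'|^2+|S|^2}2+\big(\tau(1-s)+\mu'\big)P\cdot T+nT\cdot R'\Big]\\
&\hspace{25mm}+\int\Big[(w\varphi)'\,T\cdot T'+\frac{(a\varphi^2w')'}{c\varphi}P\cdot T\Big]=0,
\end{split}\label{id2}\\
\int\zeta\,T\cdot R'=\int\Big[\frac{\varphi''}2|R|^2+(\zeta'+\mu\zeta)P\cdot R-\zeta\,T'\cdot R\Big],\label{id3}\\
P\cdot(S-nT)+R\cdot(T'+\mu T)=0.\label{id4}
\end{gather}
\end{lemma}

\begin{proof}
All integrations by parts are justified by Lemma \ref{lm_decay}. We have $T'+\mu T=i\omega P/c$ and $S-nT=i\omega R/c$. This gives \eqref{id4}, and also
\[
P\cdot T'=-\mu P\cdot T,\qquad R\cdot S=nR\cdot T .
\]
Moreover $z\cdot T=z'\cdot T'=y\cdot S=0$ and $z\cdot T'=-P\cdot T$.

To prove \eqref{id1}, let $Z=z/\varphi$, so that $Z'=P/\varphi$. Take the dot product of \eqref{E1} with $\varphi'Z=-\mu z$ and of \eqref{E2} with $\zeta'y/\zeta=\zeta'(Z+R/\zeta)$. Add and integrate. The left sides give $c\int\mu'P\cdot T$. On the right the terms in $Z\cdot R'$ cancel. Since $2a\varphi\mu'=\varphi^2+\zeta^2-\sigma\varphi'^2$, the remaining factor of $Z$ is
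\[
\mu(a\varphi P')'-\varphi'(\varphi-\sigma\varphi'')P-\zeta\zeta'P=\big(a\varphi(\mu P'-\mu'P)\big)' .
\]
So the right sides give
\[
\int\Big[\big(\tfrac12(a\mu)'+a\mu'\big)|P|^2-\zeta'P\cdot R+\tfrac c2\mu'|R|^2\Big],
\]
and $\frac12(a\mu)'+a\mu'=\frac14\varphi(3k-s)$.

To prove \eqref{id2}, take the dot product of \eqref{E1} with $w\varphi T/c$ and integrate:
\begin{multline*}
\int\big[w\varphi(|T|^2+|T'|^2+nT\cdot R')+(w\varphi)'T\cdot T'\big]\\
=\frac1c\int\varphi\big[waP'\cdot T'+aw'P'\cdot T-w(\varphi-\sigma\varphi'')P\cdot T\big].
\end{multline*}
Multiplying \eqref{flux} by $\omega/c^2$ gives
\[
\tfrac ac\big(P'\cdot T'+\mu'P\cdot T\big)+\tfrac12\big(|T|^2+|S|^2-|T'|^2\big)=0 .
\]
Use this to eliminate $P'\cdot T'$. Then \eqref{id2} follows from $P'\cdot T=\varphi\,(P\cdot T/\varphi)'$ and $\varphi-\sigma\varphi''+a\mu'=\varphi(1-s)+c\mu'$.

Finally, the dot product of \eqref{E2} with $\mu\varphi R/b$ gives
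\[
-\int\zeta'\,T\cdot R=\int\big[\tfrac12\varphi''|R|^2+(\zeta'+\mu\zeta)P\cdot R\big],
\]
which is \eqref{id3} after one integration by parts.
\end{proof}

Now add \eqref{id1} to \eqref{id2} with $w=1$, insert \eqref{id3}, and add the integral of \eqref{id4} multiplied by $(1-\beta/2)\zeta$. The terms $\zeta'P\cdot R$, which are large for fast waves, cancel. Put $\tilde R=\operatorname{sgn}(x)\sqrt\beta\,R$, so that $\mu R=\sqrt H\tilde R$. Using \eqref{rel} we obtain
\begin{equation}\label{master}
\int\varphi\Big[Q+\frac12\Big|T'-\mu T-\frac{\beta n}2R\Big|^2\Big]=0,
\end{equation}
where
\begin{align*}
Q={}&\frac{3k-s}4|P|^2+\frac{k-s+2H-\beta N/2}4|\tilde R|^2+\frac12|S|^2+\frac{3-\beta H}2|T|^2\\
&+n\sqrt H\,\tilde R\cdot\big(P+(1-\beta)T\big)+\Big(1-\frac\beta2\Big)nP\cdot S\\
&+\Big[\tau(1-s)-\frac{\beta(k-s)}2-\Big(1-\frac\beta2\Big)N\Big]P\cdot T .
\end{align*}
The condition on $A$ enters the study of $Q$ only through the bounds
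\begin{equation}\label{triangle}
0\le N<3,\qquad 0\le H\le G:=\tfrac12(3-N).
\end{equation}
For the system, $2H+N=2+2An-n^2\le3$ and $N\le A_1^{-2}\le(3+\sqrt5)/2$. In the scalar case $N=0$ and $H\le1$.

Call a quadratic form in $(P,T,\tilde R,S)$ \emph{positive} if it is nonnegative and vanishes only when $P=T=0$. We will decompose $Q$ by means of the forms
\begin{align*}
Q_1={}&\tfrac{3k}4|P|^2+\tfrac{k+2H}4|\tilde R|^2+\tfrac12|S|^2+\tfrac32|T|^2\\
&+n\sqrt H\,\tilde R\cdot(P+T)+nP\cdot S+(1-N)P\cdot T,\\
Q_2(\varsigma,\Gamma)={}&\tfrac{3k-\varsigma H}4|P|^2+\tfrac{k+(2-\varsigma)H-N/2}4|\tilde R|^2+\tfrac12|S|^2+\tfrac{3-H}2|T|^2\\
&+n\sqrt H\,\tilde R\cdot P+\tfrac n2P\cdot S+\Gamma P\cdot T,\\
Q_3={}&Q_1+nT\cdot S+\big(\tfrac k2+N-\tfrac32\beta H\big)P\cdot T .
\end{align*}
Note that $0\le\beta\le1$, because $\sigma\le1$.

\begin{lemma}\label{lm_forms}
The forms $Q_1-\frac H2|T|^2$ and $Q_3$ are positive. So is $Q_2(\varsigma,\Gamma)$ if $0\le\varsigma\le1$ and $|\Gamma|\le\max\{\frac12+N,\,1+\frac N2\}$.
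\end{lemma}

\begin{proof}
In each case we minimize over $\tilde R$ and $S$. By \eqref{triangle}, $NH/(k+2H)\le NG/4$. Hence
\begin{align*}
Q_1-\tfrac H2|T|^2&\ge\tfrac{3+N}4(|P|^2+|T|^2)+(1-N)P\cdot T-\tfrac{NG}4|P+T|^2\\
&=\tfrac{1+(2-N)^2}8|P+T|^2+\tfrac{1+3N}8|P-T|^2 .
\end{align*}
In the same way,
\[
Q_3\ge\tfrac{6-N+N^2}8|P|^2+\big[G(1-\tfrac N2)-\tfrac32\beta H\big]P\cdot T+\tfrac{G(4-N)}4|T|^2 .
\]
The middle coefficient has modulus at most $\frac G2\max\{2,1+N\}$, and $0<G\le\frac38(4-N)$. So it suffices that $4(6-N+N^2)>3\max\{2,1+N\}^2$. This is clear for $N\le1$. For $1<N<3$ it is the inequality $(3-N)(7-N)>0$.

Finally, $Q_2\ge\alpha_0|P|^2+\Gamma P\cdot T+\frac{3+N}4|T|^2$, where
\[
\alpha_0=\frac{3k-G}4-\frac N8-\frac{NG}{1+N/2+G}=\frac{15+6N+8N^2}{40}.
\]
We need $(3+N)\alpha_0>\Gamma^2$. Now
\begin{align*}
40\big[(3+N)\alpha_0-(\tfrac12+N)^2\big]&=35-7N-10N^2+8N^3\ge35-11N>0,\\
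40\big[(3+N)\alpha_0-(1+\tfrac N2)^2\big]&=5-7N+20N^2+8N^3>0,
\end{align*}
where we used $8N^3+4N\ge10N^2$.
\end{proof}

\subsection{The case when $0\le\sigma\le1$}

Since $s=\sigma\beta H$ and $\tau+\beta-1=\sigma\tau\beta$, comparison of coefficients gives
\begin{equation}\label{dec1}
Q=(1-\beta)Q_1+\beta Q_2(\sigma,\Gamma),\qquad
\Gamma=\sigma\tau(1-H)+\tfrac12\sigma\beta H-\tfrac12-N .
\end{equation}
The numbers $\sigma,\tau,\beta$ lie in $[0,1]$, and $H\le\frac32$. So $\Gamma\le\frac12$. Also $\sigma\tau(1-H)\ge\min\{0,\frac{N-1}2\}$, so $\Gamma\ge-\max\{\frac12+N,1+\frac N2\}$. By Lemma \ref{lm_forms}, $Q$ is positive.

\subsection{The case when $\sigma<0$}

Here we use \eqref{id2} a second time, with the weight $W=-\sigma\beta\ge0$. Put $q=-\sigma\varphi/a\in(0,1)$. From the definitions and \eqref{rel},
\begin{gather*}
\beta=(1-\tau)(1-q),\qquad \tau W=q(1-\tau),\qquad W\varphi/b=q,\qquad s=-WH,\\
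W'=(1+W)q\mu,\qquad W\mu'=\tfrac12\beta q(k-s),\\
\frac{(a\varphi^2W')'}{c\varphi^2}=\tau(1+W)\Big(\frac{qk}2+\Big(3-\frac{3q}2\Big)s\Big).
\end{gather*}
By \eqref{E2}, $WnT\cdot R'=(W+q)nT\cdot S+NqP\cdot T$. Moreover $(W\varphi)'=-W\varphi\mu(1-q-\varphi/b)$, so completing the square in $T'$ gives
\begin{align*}
\tfrac12W\varphi|T'|^2+(W\varphi)'T\cdot T'
&\ge-\tfrac12W\varphi\mu^2\big((1-q)^2+\varphi^2/b^2\big)|T|^2\\
&\ge-\tfrac12\varphi H\big(W(1-q)^2+\tau(1-q)\big)|T|^2 .
\end{align*}
Here we used $W\beta\varphi^2/b^2=q\tau(1-q)$. Thus \eqref{id2} yields
\begin{equation}\label{master2}
\int\varphi\,\tilde Q\le0,
\end{equation}
where
\begin{align*}
\tilde Q={}&\tfrac W2\big(3|T|^2+|S|^2\big)-\tfrac H2\big(W(1-q)^2+\tau(1-q)\big)|T|^2+(W+q)nT\cdot S\\
&+\Big[q\big(\tfrac k2+N\big)+\tau W\Big(1-\big(3-\tfrac{3q}2\big)H-\big(\tfrac32-q\big)WH\Big)\Big]P\cdot T .
\end{align*}
Since $\tau+\tau W=1-\beta$ and $\tau W(1-q)=q\beta$, the coefficient of $P\cdot T$ in $Q+\tilde Q$ is
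\[
(1-\beta)(1-N)-\beta\big(\tfrac12+N\big)+q\big(\tfrac k2+N-\tfrac32\beta H\big)-\tfrac12WH(1+2q\beta).
\]
We have $\beta+\tau(1-q)+q=1$. Comparing the other coefficients as well, we find
\begin{equation}\label{dec2}
Q+\tilde Q=\beta Q_2\big(0,-\tfrac12-N\big)+\tau(1-q)\big(Q_1-\tfrac H2|T|^2\big)+qQ_3+WQ_4,
\end{equation}
where
\[
Q_4=\tfrac H4\big(|P|^2+|\tilde R|^2\big)-\tfrac H2(1+2q\beta)P\cdot T+\tfrac12|S|^2+nT\cdot S+\tfrac{3-H(1-q)^2}2|T|^2 .
\]
Minimizing over $P,\tilde R,S$ gives
\[
Q_4\ge\Big(G-H\Big[\tfrac14(1+2q\beta)^2+\tfrac12(1-q)^2\Big]\Big)|T|^2 .
\]
As $q\beta\le q(1-q)$, the square bracket is at most $\frac9{16}+\frac{49}{128}<1$ for $q\ge\frac18$, and at most $\frac{25}{64}+\frac12<1$ for $q\le\frac18$. Hence $Q_4\ge0$. By \eqref{dec2} and Lemma \ref{lm_forms}, $Q+\tilde Q$ is positive.

\begin{proof}[Proof of Theorem \ref{thm_spec}]
If $0\le\sigma\le1$, then \eqref{master} and the positivity of $Q$ give $T\equiv0$. If $\sigma<0$, the same follows from \eqref{master}, \eqref{master2} and the positivity of $Q+\tilde Q$. Thus $z\equiv0$. Then $by'=i\omega y$, so $|y|$ is constant and therefore zero.
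\end{proof}

\subsection{A resolvent estimate}

\begin{proposition}\label{prop_res}
For each $\Omega>0$ there is $C_\Omega$ such that, for $\omega\in[-\Omega,\Omega]$, $\vs\in X_\gamma$ and $m\in\mathbb C^2$,
\[
\|\vs\|_{X_\gamma}+|m|\le C_\Omega\Big(\|(i\omega-\cG)\vs-m_1\vp'-m_2\partial_c\vp\|_{Y_\gamma}+|(\vs,\vp)|+|(\vs,\vp')|\Big).
\]
\end{proposition}

\begin{proof}
Suppose first that the right side vanishes. We claim that $\vs$ lies in the space $\mathcal V=\operatorname{span}\{\vp',\partial_c\vp\}$. If $\omega\neq0$, this follows from Theorem \ref{thm_spec}, since $i\omega-\cG$ maps $\mathcal V$ onto itself by \eqref{kernel}. If $\omega=0$, the inner product with $\vp$ gives $m_2=0$. Then $\cH(\vs-m_1\partial_c\vp)$ is constant, and hence zero by the decay at $+\infty$. Every solution of $K\psi=0$ that decays at $+\infty$ is a multiple of $\varphi'$, so again $\vs\in\mathcal V$. The orthogonality conditions, parity and Lemma \ref{lm_coer} now give $\vs=0$, and then $m=0$.

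If the estimate fails, there are $\omega_j\to\omega$ and $(\vs_j,m^j)$ for which the left side is $1$ and the right side tends to $0$. By the first step, $\vs_j\rightharpoonup0$ in $X_\gamma$ and $m^j\to0$. So $(i\omega-\cG)\vs_j\to0$ in $Y_\gamma$. By Rellich's theorem, $\psi_j$ and the nonlocal term $p'*g_1$ in \eqref{gen} tend to $0$ in $L^2_{\rm loc}$, and $\theta_j\to0$ in $H^{-1}_{\rm loc}$. Hence $(a\psi_j)'\to0$ in $L^2_{\rm loc}$ and $(b\theta_j)'\to0$ in $H^{-1}_{\rm loc}$. It follows that $\vs_j\to0$ in $H^1_{\rm loc}\times L^2_{\rm loc}$.

The coefficients of $\cG-\cG_\infty$ decay, so $(i\omega-\cG_\infty)\vs_j\to0$ in $Y_\gamma$. After conjugation with $e^{\gamma x}$, the operator $i\omega-\cG_\infty$ is a Fourier multiplier. Its symbol is invertible by Lemma \ref{lm_free}(2), and its principal part as a map from $X$ to $Y$ is $-c\partial_x$. So it is an isomorphism from $X_\gamma$ to $Y_\gamma$. Thus $\vs_j\to0$ in $X_\gamma$, a contradiction.
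\end{proof}

\section{Asymptotic stability}\label{sec_stab}

We can now state the main result.

\begin{theorem}\label{thm_main}
Assume \eqref{hyp} with $c=c_0$, and let $A_1<v<c_0$. There are $\delta_0,C>0$ with the following property. Let $\vu$ be any admissible solution with
\[
\delta:=\|\vu_0-\vp_{c_0}\|_X\le\delta_0 .
\]
Then there are Lipschitz functions $r(t)$ and $c(t)$ such that $\vs(t)=\vu(t,\cdot+r(t))-\vp_{c(t)}$ satisfies
\begin{equation}\label{main1}
\sup_{t\ge0}\big(\|\vs(t)\|_X+|c(t)-c_0|\big)\le C\delta,\qquad
\int_0^\infty\|e^{-|x|}\vs(t)\|_X^2\,dt\le C\delta^2 .
\end{equation}
Moreover, $c(t)$ and $r(t)/t$ tend to a common limit $c_+$, and
\begin{equation}\label{main2}
\lim_{t\to\infty}\big\|\vu(t)-\vp_{c_+}(\cdot-r(t))\big\|_{H^1(x>vt)\times L^2(x>vt)}=0 .
\end{equation}
\end{theorem}

\begin{remark}\label{rk_range}
(i) By reflection, the theorem applies to all waves of the system with $c<A_2$, for every $A\ge0$. The convergence then holds on $x<vt$, for any fixed $v\in(c,A_2)$.

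(ii) We do not claim that the bound $A\le1$ is sharp. However, as $A\to\infty$ the largest linear group velocity grows like $A/8$, while $A_1\to0$. Slow solitary waves are then overtaken by radiation, and a different argument would be needed.
\end{remark}

Fix $v_1\in(A_1,v)$. We take $\gamma$ as in Section \ref{sec_lin} for the speed $c_0$, and small enough in terms of $v_1$ for Lemma \ref{lm_far} below. Implicit constants depend only on $\sigma,A,c_0,v_1$ and $\gamma$, and $\delta$ is always assumed small. We first extend orbital stability to admissible solutions.

\begin{lemma}\label{lm_mod}
There are Lipschitz functions $r,c$ on $[0,\infty)$ such that, for all $t$,
\begin{equation}\label{orth}
(\vs,\vp_c)=(\vs,\vp_c')=0,\qquad \|\vs\|_X^2+\ell(t)+|c-c_0|^2\lesssim\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
For free parameters $(r,c)$ put $\vs=\vu(t,\cdot+r)-\vp_c$. By \eqref{weak}, $\vu$ is Lipschitz with values in $Y$. So $(\vs,\vp_c')$ and $(\vs,\vp_c)$ are Lipschitz in $t$ and smooth in $(r,c)$. Their Jacobian in $(r,c)$ is $\operatorname{diag}\big(\|\vp_c'\|_X^2,-\frac d{dc}E(\vp_c)\big)+O(\|\vs\|_X)$. The quantity
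\[
\Delta^2:=\tfrac12\|\vs\|_X^2+\ell(t)=E(\vu_0)-\big(\vu(t),\vp_c(\cdot-r)\big)+E(\vp_c)
\]
is continuous in $(t,r,c)$. The implicit function theorem therefore gives Lipschitz functions $r(t),c(t)$ satisfying the orthogonality conditions for as long as $\Delta$ and $|c-c_0|$ stay below a small constant. Both are $O(\delta)$ at $t=0$.

On that interval $\Delta^2=E(\vu_0)-E(\vp_c)$, so Lemma \ref{lm_coer} gives $|c-c_0|\lesssim\delta+\Delta^2$. Let $\mathcal S=c_0E-F$. The characteristic speeds on the wave $\vp_{c_0}$ are bounded above by a constant smaller than $c_0$. So Definition \ref{def_sol}(iii) gives
\[
\mathcal S(\vu_0)-\mathcal S(\vu(t))=(c_0-V(t))\ell(t)\gtrsim\ell(t).
\]
Since $\mathcal S'(\vp_{c_0})=0$, we have $|\mathcal S(\vu_0)-\mathcal S(\vp_c)|\lesssim\delta^2+|c-c_0|^2$. Also $\langle\mathcal S'(\vp_c),\vs\rangle=(c_0-c)(\vp_c,\vs)=0$. Taylor expansion and Lemma \ref{lm_coer} then give $\mathcal S(\vu(t))-\mathcal S(\vp_c)\gtrsim\|\vs\|_X^2$. Altogether $\Delta^2\lesssim\delta^2+\Delta^4$, and a continuity argument ends the proof.
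\end{proof}

The next lemma compares $\vu$ with a general smooth function.

\begin{lemma}\label{lm_rel}
Let $(\varphi,\zeta)$ be locally Lipschitz in $t$ with values in every $H^j\times H^j$. Suppose that it solves \eqref{weak}, without defect measures, with right sides $-f_1$ and $-f_2$. Put $(\psi,\theta)=\vu-(\varphi,\zeta)$, define $g_1$ by \eqref{gen}, and set
\begin{gather*}
\fe=\tfrac12(\psi^2+\psi_x^2+\theta^2+\nu_1+\nu_2),\qquad
\fd=\tfrac12(\sigma\psi_x^2+\theta^2+\sigma\nu_1+\nu_2),\\
g_2=\tfrac{3-\sigma}2\psi^2+\fd,\qquad
\fj=(\varphi+\psi)\fd+\psi\,p*(g_1+g_2)+\tfrac A2\psi^2+\tfrac{\sigma-1}2\psi^3,\\
\fr=-\varphi_x\fd-\psi\big[\sigma\varphi_x\psi+((2\sigma-3)\varphi+\sigma\varphi_{xx})\psi_x+\zeta_x\theta\big]+f_1\psi+f_{1,x}\psi_x+f_2\theta .
\end{gather*}
Then $\fe_t+\fj_x\le\fr$ in the sense of distributions, up to $t=0$, where the initial value of $\fe$ contains no defect measures.
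\end{lemma}

\begin{proof}
The difference satisfies
\begin{equation}\label{diff}
\begin{aligned}
\psi_t+\big(\sigma\varphi\psi+\tfrac\sigma2\psi^2+p*(g_1+g_2)\big)_x&=f_1,\\
\theta_t+\big((\ri+\zeta)\psi+\varphi\theta+\psi\theta\big)_x&=f_2 .
\end{aligned}
\end{equation}
For smooth functions and $\nu_1=\nu_2=0$, multiply the first equation by $\psi$, its derivative by $\psi_x$, and the second by $\theta$. Using $(p*g)_{xx}=p*g-g$, we get $\fe_t+\fj_x=\fr$.

In general, write
\[
\fe=\mathcal E-(\varphi u+\varphi_xu_x+\zeta\eta)+\tfrac12(\varphi^2+\varphi_x^2+\zeta^2).
\]
Bound $\mathcal E_t$ by $-\mathcal J_x$, and compute the time derivatives of the other terms from the equations. This is legitimate because those terms are affine in $\vu$ with smooth coefficients. We obtain $\fe_t\le\mathcal R$, where $\mathcal R$ contains no time derivatives. It remains to check that $\mathcal R=\fr-\fj_x$ at each fixed time.

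When $\nu_1=\nu_2=0$, this holds for smooth $\vu$ by the computation above. It extends to $\vu\in X$ by density, since both sides are continuous from $X$ to the distributions. With $D=\frac12(\sigma\nu_1+\nu_2)$, the measures add to $\mathcal R$ the terms
\[
-(uD+u\,p*D)_x+(\varphi\,p*D)_x-\varphi_xD=-(uD+\psi\,p*D)_x-\varphi_xD .
\]
These are exactly the terms they add to $\fr-\fj_x$.
\end{proof}

We apply the lemma with $\vp_{c(t)}(x-r(t))$, and from now on we work in the frame moving with $r(t)$. Put $m_1=\dot r-c$ and $m_2=-\dot c$. Then $(f_1,f_2)=m_1\vp_c'+m_2\partial_c\vp_c$, and \eqref{diff} becomes
\begin{equation}\label{pert}
\vs_t=\cG_c\vs+m_1(\vp_c'+\vs_x)+m_2\partial_c\vp_c+\vec n,\qquad
\vec n=-\partial_x\big(\tfrac\sigma2\psi^2+p*g_2,\ \psi\theta\big).
\end{equation}
Let $\Psi(t,x)\ge0$ be bounded, smooth in $x$ and Lipschitz, with $\Psi_t$ continuous in $x$. The measures $\fe,\fj,\fr$ have uniformly bounded mass, so Lemma \ref{lm_rel} gives, for a.e. $t$,
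\begin{equation}\label{virial}
\int\Psi\fe(t)+\int_0^t\!\!\int\big[\Psi_x(\dot r\fe-\fj)-\Psi_t\fe\big]\le\int\Psi\fe(0)+\int_0^t\!\!\int\Psi\fr .
\end{equation}
For $B\ge0$ define
\[
\chi_B(x)=\frac1{1+e^{3\gamma(x-B)}},\qquad \varpi=e^{\gamma x}\chi_0,\qquad \cN(t)=\int\varpi^2\fe(t).
\]
Note that $\varpi\gtrsim e^{-2\gamma|x|}$. By \eqref{loss} and \eqref{orth}, $\cN\lesssim\int\fe\lesssim\delta^2$. We will use freely that convolution with $p$ or $p'$ is bounded on $L^2$, and from measures to $L^1\cap L^2$, with respect to any weight whose logarithmic derivative is at most $4\gamma$ in modulus. For example,
\begin{equation}\label{nonlin}
\|\varpi\vec n\|_Y\lesssim\|\psi\|_{L^\infty}\cN^{1/2}+\int\varpi\fe\lesssim\delta\cN^{1/2}.
\end{equation}

Now differentiate the orthogonality conditions. By \eqref{kernel}, the first one gives
\[
m_2\big[(\partial_c\vp_c,\vp_c)-(\vs,\partial_c\vp_c)\big]=-(\vec n,\vp_c)=O(\cN).
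\]
The second gives $m_1\|\vp_c'\|_X^2=\langle\cH_c\vp_c'',\vs\rangle+O(\cN+\delta|m|)$. Consequently
\begin{equation}\label{modeq}
|m_2|\lesssim\cN,\qquad |m_1|\lesssim\|\varpi\vs\|_Y+\cN\lesssim\cN^{1/2},\qquad \|\varpi\vs_t\|_Y\lesssim\cN^{1/2}.
\end{equation}

The first virial estimate controls the energy that crosses a curve moving faster than the linear waves.

\begin{lemma}\label{lm_far}
Let $\Psi_0(x)=1+\tanh(2\gamma x)$, and let $B(t)$ be a real Lipschitz function with $\dot r+\dot B\ge v_1$. For a.e. $t$,
\[
\int\Psi_0(x-B(t))\fe(t)+\int_0^t\!\!\int e^{-4\gamma|x-B|}\fe
\lesssim\int\Psi_0(x-B(0))\fe(0)+\int_0^t\min\{1,e^{-4\gamma B}\}\,\cN .
\]
\end{lemma}

\begin{proof}
Take $\Psi=\Psi_0(x-B(t))$ in \eqref{virial}. The integrand on the left is at least $\Psi_x(v_1\fe-\fj)$. Let $\fj_0=\psi\,p*(\ri\theta-A\psi)+\frac A2\psi^2$. Apart from the nonnegative defect measures, $\int(v_1\fe-\fj_0)$ is the quadratic form with symbol $\frac12q_{v_1}$. The weight $w=\sqrt{\Psi_x}$ satisfies $|w'|\le2\gamma w$. Hence conjugation by $w$ changes $\partial_x$ and $p*$ by operators of norm $O(\gamma)$ on $L^2$. Applying Lemma \ref{lm_free}(1) to $w\vs$, we get for small $\gamma$
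\[
\int\Psi_x(v_1\fe-\fj_0)\gtrsim\int\Psi_x\fe .
\]

The cubic terms of $\fj$ contribute $O(\delta)\int\Psi_x\fe$. Every other term of $\fj-\fj_0$, and every term of $\fr$, has a coefficient that is $O(e^{-\kappa|x|})$. By Young's inequality, their total is bounded by a small multiple of $\int\Psi_x\fe$ plus a constant times
\[
\int(\Psi+\Psi_x)e^{-\kappa|x|}\big(\fe+|m|^2\big).
\]
Finally, $\Psi+\Psi_x\lesssim\min\{1,e^{-4\gamma B}\}e^{4\gamma|x|}$, $\kappa\ge10\gamma$ and $|m|^2\lesssim\cN$.
\end{proof}

Fix $t_*<\infty$ and let $\mathcal Z=\int_0^{t_*}\cN\,dt$. No constant below depends on $t_*$. The second virial estimate gains one derivative near the wave.

\begin{lemma}\label{lm_near}
We have $\mathcal Z\lesssim\delta^2+\int_0^{t_*}\|\varpi\vs\|_Y^2\,dt$.
\end{lemma}

\begin{proof}
For the system, $\varphi\fd\le\varphi\fe\le(c-A_1)\fe$. In the scalar case, $\varphi\fd\le\max\{\sigma,0\}\varphi\fe$ and $\inf a>0$. In both cases $\dot r\fe-(\varphi+\psi)\fd\ge c_1\fe$ for some $c_1>0$.

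Take $\Psi=\exp\big(C_1\int_{-\infty}^x\varpi^2\big)$ in \eqref{virial}, with $C_1$ so large that $|\varphi'\fd|\le\frac12c_1C_1\varpi^2\fe$. Then
\[
\Psi'\big(\dot r\fe-(\varphi+\psi)\fd\big)+\Psi\varphi'\fd\gtrsim\varpi^2\fe .
\]
Each remaining term of $\Psi'\fj$ and $\Psi\fr$ contains a factor $m_1$ or $m_2$, or an undifferentiated factor $\psi$. Their integrals are bounded by a constant times $(\|\varpi\psi\|_{L^2}+|m|)\cN^{1/2}+\delta\cN$. The lemma follows from \eqref{modeq} and Young's inequality.
\end{proof}

\begin{lemma}\label{lm_int}
We have $\int_0^\infty\cN\,dt\lesssim\delta^2$.
\end{lemma}

\begin{proof}
Extend all functions by zero outside $[0,t_*]$, and let $\mathcal F$ be the Fourier transform in $t$. We split the integral in Lemma \ref{lm_near} at a frequency $\Omega\ge1$. Since
\[
i\omega\mathcal F\vs=\mathcal F(\vs_t)+\vs(0)-e^{-i\omega t_*}\vs(t_*),
\]
the last bound in \eqref{modeq} gives
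\begin{equation}\label{high}
\int_{|\omega|>\Omega}\|\varpi\mathcal F\vs\|_Y^2\,d\omega\lesssim\Omega^{-2}\mathcal Z+\delta^2 .
\end{equation}

For the low frequencies, fix $B\ge0$ and write $\cG=\cG_{c_0}$ and $\vp=\vp_{c_0}$. The function $\vec w=\chi_B\vs$ is bounded in $X_\gamma$. By \eqref{pert},
\[
\vec w_t-\cG\vec w-m_1\vp'-m_2\partial_c\vp=[\chi_B,\cG]\vs+\vec g,
\]
where
\[
\vec g=\chi_B\big((\cG_c-\cG)\vs+m_1\vs_x+\vec n\big)+m_1(\chi_B\vp_c'-\vp')+m_2(\chi_B\partial_c\vp_c-\partial_c\vp).
\]
We have $e^{\gamma x}\chi_B\le e^{3\gamma B}\varpi$ and $1-\chi_B\le e^{3\gamma(x-B)}$. So \eqref{orth}, \eqref{nonlin} and \eqref{modeq} give, uniformly in $B$,
\[
\|\vec g\|_{Y_\gamma}+|(\vec w,\vp)|+|(\vec w,\vp')|\lesssim\big(e^{-3\gamma B}+e^{3\gamma B}\delta\big)\cN^{1/2}.
\]
The local terms of the commutator contain the factor $\chi_B'$. For the nonlocal term we use $|\chi_B(x)-\chi_B(x')|\le|x-x'|e^{3\gamma|x-x'|}|\chi_B'(x')|$. Since $e^{\gamma x}|\chi_B'|\le e^{\gamma B}e^{-2\gamma|x-B|}$, Lemma \ref{lm_far} with constant $B$ yields
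\[
\int_0^{t_*}\|[\chi_B,\cG]\vs\|_{Y_\gamma}^2\,dt\lesssim e^{2\gamma B}\int_0^{t_*}\!\!\int e^{-4\gamma|x-B|}\fe
\lesssim e^{2\gamma B}\delta^2+e^{-2\gamma B}\mathcal Z .
\]
Now apply Proposition \ref{prop_res} to $\mathcal F\vec w(\omega)$ and $\mathcal Fm(\omega)$. The boundary terms at $t=0$ and $t=t_*$ are $O(e^{3\gamma B}\delta)$ in $Y_\gamma$. As $\chi_0\le\chi_B$, Plancherel's theorem gives
\begin{equation}\label{low}
\int_{|\omega|\le\Omega}\|\varpi\mathcal F\vs\|_Y^2\,d\omega
\le C_\Omega'\Big(e^{6\gamma B}\delta^2+\big(e^{-2\gamma B}+e^{6\gamma B}\delta^2\big)\mathcal Z\Big),
\end{equation}
with $C'_\Omega$ independent of $B$.

Insert \eqref{high} and \eqref{low} in Lemma \ref{lm_near}. Choose first $\Omega$ large, then $B$ large, and finally $\delta_0$ small. All terms containing the finite quantity $\mathcal Z$ can then be absorbed on the left. Hence $\mathcal Z\lesssim\delta^2$, and we let $t_*\to\infty$.
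\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Lemmas \ref{lm_mod} and \ref{lm_int} give \eqref{main1}. By \eqref{modeq}, $\dot c\in L^1(0,\infty)$ and $\dot r-c\in L^2(0,\infty)$. So $c(t)$ has a limit $c_+$, and $r(t)/t\to c_+$.

Apply Lemma \ref{lm_far} with $B(t)=x_0+v_1t-r(t)$. By Lemma \ref{lm_int} and dominated convergence, its right side tends to zero as $x_0\to+\infty$, uniformly in $t$. Given $\varepsilon>0$, we can therefore fix $x_0$ such that
\[
\int\Psi_0(x-B(t))\,(\psi^2+\psi_x^2+\theta^2)(t,x)\,dx\le\varepsilon
\]
for a.e. $t$. By weak lower semicontinuity this holds for all $t$. For large $t$ we have $vt>x_0+v_1t$, and so $\Psi_0(x-B(t))\ge1$ wherever $x+r(t)>vt$. Since $\vp_{c(t)}\to\vp_{c_+}$ in $X$, this proves \eqref{main2}.
\end{proof}

\section{Global solutions}\label{sec_global}

Smooth data give global classical solutions when $\sigma=0$ \cite{CLQ}, and when $\sigma=1$ and $\inf\rho_0>0$ (see \cite{GHR}). In general solutions may break \cite{CL,CS}. We show that Theorem \ref{thm_main} nevertheless applies to every datum near the wave. We use vanishing viscosity, as was done for the scalar equations in \cite{XZ,CHK}.

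\begin{theorem}\label{thm_exist}
Let $\sigma,A\in\R$. For every $\vu_0\in X$ there is an admissible solution. If \eqref{sys} has a classical solution with this datum which is continuous from $[0,t_0]$ into every $H^j\times H^j$, then all admissible solutions coincide with it on $[0,t_0]$.
\end{theorem}

After breaking we claim neither uniqueness nor that the defect measures vanish. Neither property was used in Section \ref{sec_stab}.

\begin{proof}
For the second assertion, apply Lemma \ref{lm_rel} with the classical solution and $f_1=f_2=0$. Its proof does not use \eqref{hyp}. Since $|\fr|\lesssim\fe$, Gronwall's inequality gives $\fe=0$.

For the first, add $\epsilon u_{xx}$ and $\epsilon\eta_{xx}$ to the right sides of \eqref{weak}, with $\nu_1=\nu_2=0$, and take $H^\infty$ data converging to $\vu_0$ in $X$. The nonlinearity is locally Lipschitz from $X$ to $Y$, and the heat semigroup maps $Y$ to $X$ with norm $O(1+(\epsilon t)^{-1/2})$. So there is a local solution $\vu^\epsilon$ whose lifespan depends only on $\epsilon$ and the norm in $X$. Higher regularity persists by the usual product estimates. The solution satisfies
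\begin{equation}\label{visc}
\mathcal E_t+\mathcal J_x=\epsilon\mathcal E_{xx}-\epsilon(u_x^2+u_{xx}^2+\eta_x^2).
\end{equation}
Hence it is global and bounded in $X$, and $\epsilon\iint(u_{xx}^2+\eta_x^2)$ is bounded, uniformly in $\epsilon\le1$. As $\mathcal J$ is bounded in $L^1(\R)$, \eqref{visc} also gives
\[
\int_{|x|>2l}\mathcal E(t)\le\int_{|x|>l}\mathcal E(0)+Ct/l,\qquad l\ge1 .
\]

By the Arzel\`a-Ascoli theorem there is a sequence $\epsilon\to0$ along which $\vu^\epsilon(t)\rightharpoonup\vu(t)$ in $X$ for all $t$, and $u^\epsilon\to u$ in $L^2\cap L^\infty$ locally uniformly in $t$. The limit is weakly continuous. We may also assume that $(u_x^\epsilon)^2$ and $(\eta^\epsilon)^2$ converge weakly as measures to $u_x^2+\nu_1$ and $\eta^2+\nu_2$. By the energy bound, $\nu_i=\nu_i(t)\,dt$ with $\nu_i(t)\ge0$ of bounded mass. In \eqref{weak} and \eqref{visc}, these weakly convergent quantities are multiplied only by uniformly convergent ones. So (i) and (ii) of Definition \ref{def_sol} hold.

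It remains to check (iii). For the viscous solution,
\[
\frac{dF}{dt}=-\epsilon\int u(\sigma u_{xx}^2+\eta_x^2)+\epsilon\int\big[(A-3u)u_x^2-2(\ri+\eta)u_x\eta_x\big].
\]
The last term is $O\big(\epsilon(1+\|\eta_x\|_{L^2}^{3/2})\big)$, so its integral over $[0,t]$ is $O(\epsilon^{1/4})$. For fixed $t$ we therefore have, as $\epsilon\to0$,
\begin{align*}
\ell(t)={}&\epsilon\int_0^t\!\!\int\big[(u^\epsilon_{xx})^2+(\eta_x^\epsilon)^2\big]
+\frac12\int\big[(u^\epsilon_x-u_x)^2+(\eta^\epsilon-\eta)^2\big](t)+o(1),\\
F(\vu_0)-F(\vu(t))={}&\epsilon\int_0^t\!\!\int u\big[\sigma(u^\epsilon_{xx})^2+(\eta_x^\epsilon)^2\big]\\
&+\frac12\int u\big[\sigma(u^\epsilon_x-u_x)^2+(\eta^\epsilon-\eta)^2\big](t)+o(1).
\end{align*}
The second expression is obtained from the first by weighting each nonnegative term with $\sigma u$ or $u$. This proves (iii).
\end{proof}

\end{document}
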